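\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\def\P{\mathbb P}
\newcommand{\oo}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\cc}{\mathcal C}
\def\<{\langle}
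\def\>{\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Verlinde-type formulas in every cohomological degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective surface of Kodaira dimension $-\infty$, and let $M(n)$ be the moduli space of semistable sheaves of rank $r\ge2$ with fixed determinant and $c_2=n$. For $r=2$ and certain polarized rational surfaces, G\"ottsche proved that the Euler characteristics of the determinant bundles $\mu(L)$ have a rational generating function. We prove rationality of the two-variable series $\sum h^i(M(n),\mu(L))s^it^n$, for all $X$, $r$, $L$ and all polarizations, with denominator $(1-t)^{h^0(L)}(1-s^{2r}t)^{h^0(rK_X-L)}$. This follows from a finite generation theorem for Hecke operators acting on the cohomology. If $|L|$ contains a smooth connected curve of genus $g$, we show that the denominator is optimal and that the numerator takes the value $r^g$ at $(s,t)=(0,1)$.
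\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $X$ is a smooth complex projective surface of Kodaira dimension $-\infty$, for instance a rational surface, and $\omega$ is an ample class. We fix $r\ge2$ and $c_1\in\Pic(X)$. We write $M_\omega(n)$ for the moduli space of Gieseker $\omega$-semistable sheaves of rank $r$, determinant $c_1$ and second Chern class $n$. A line bundle $L$ on $X$ such that $r$ divides $\<c_1,L\>$ gives a determinant bundle $\mu(L)$ on $M_\omega(n)$. (The convention for $\omega$ on a wall is given in \S\ref{det}.)

The dimensions $h^0(M_\omega(n),\mu(L))$ are the surface analogues of the Verlinde numbers. They are usually studied through the Euler characteristics, the $K$-theoretic Donaldson invariants. For $r=2$ the wallcrossing of these invariants was found in \cite{GNY}, and a number of generating functions were computed in \cite{GY}. G\"ottsche \cite[Thm.~1.2]{G1} then proved that $\sum_n\chi(M_\omega(n),\mu(L))t^n$ is a Laurent polynomial divided by some power of $1-t$. In his theorem $r=2$, the surface is $\P^2$, $\P^1\times\P^1$ or a blowup of $\P^2$, and $\<\omega,K_X\><0$; on a blowup, $\omega$ also has to lie in a given neighbourhood of the hyperplane class. Later work includes conjectural formulas for surfaces with $p_g>0$ \cite{GKW}, \cite{G2} and a gauge-theoretic derivation \cite{KMMTZ}. All these formulas are for Euler characteristics, and they give individual cohomology groups only where a vanishing theorem applies.

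We study the series which records every cohomology group,
$$Z^{\omega}(L;s,t):=\sum_{n,i}h^i(M_\omega(n),\mu(L))\,s^it^n .$$

\begin{Theorem}\label{main}
Let $L$ be any line bundle on $X$ such that $r$ divides $\<c_1,L\>$.
\begin{enumerate}
\item There is a $P(s,t)\in\Z[s,t^{\pm1}]$ with
$$Z^\omega(L;s,t)=\frac{P(s,t)}{(1-t)^{h^0(X,L)}\,(1-s^{2r}t)^{h^0(X,\,rK_X-L)}}.$$
\item For any two ample classes, $Z^\omega(L;s,t)-Z^{\omega'}(L;s,t)\in\Z[s,t^{\pm1}]$. Its degree in $t$ is bounded when $\omega,\omega'$ range over a compact set of ample classes which are negative on $K_X$.
\item If $|L|$ contains a smooth connected curve of genus $g$, then $P(0,1)=r^g$. Thus the denominator in {\rm(1)} is optimal, and
$$h^0(M_\omega(n),\mu(L))\sim r^{g}\,\frac{n^{\dim|L|}}{(\dim|L|)!}\qquad(n\to\infty).$$
\end{enumerate}
\end{Theorem}

At most one of the two exponents in (1) is nonzero. Putting $r=2$, $s=-1$ and $t=\Lambda^4$ in (1) and (2) gives \cite[Thm.~1.2]{G1}, with an explicit exponent and without the restrictions on $X$ and $\omega$. The uniform bound in (2) covers the average over adjacent chambers which is used there on walls. Rationality comes from the following structural result.

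\begin{Theorem}\label{fingen}
Assume in addition $H^0(X,rK_X-L)=0$. For $n_0$ sufficiently large, modifications of sheaves at points make
$$D(L):=\bigoplus_{n\ge n_0}\ \bigoplus_{i}H^i(M_\omega(n),\mu(L))^\vee$$
a finitely generated module over $\Sym H^0(X,L)^\vee$. Linear forms preserve $i$ and raise $n$ by $1$.
\end{Theorem}

\begin{Corollary}\label{cor}
If $rK_X-L$ is not effective, there is an $i_0$, independent of $n$, such that $H^i(M_\omega(n),\mu(L))=0$ for $i>i_0$, and each $h^i(M_\omega(n),\mu(L))$ is a polynomial in $n$ for $n\gg0$. If $L$ is not effective either, then $\mu(L)$ has no cohomology at all for $n\gg0$.
\end{Corollary}

\begin{Remark}
Higher cohomology can persist for all large $n$ (Remark~\ref{example}), so these statements do not reduce to Euler characteristics. For $L$ sufficiently ample, Theorem~\ref{main} gives in every rank the denominator $(1-t)^{\chi(L)}$ of \cite[Conj.~1.7(1)]{G1}, and the analogue of \cite[Conj.~1.7(2)]{G1} for $h^0$. We do not treat the positivity and symmetry statements of that conjecture. Our proof needs moving rational curves, so it does not reach surfaces of nonnegative Kodaira dimension.
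\end{Remark}

{\bf Approach.}
The modular forms and blowup polynomials of \cite{G1} are not used. Each $x\in X$ gives an operator $e_x$ on the cohomology of $\mu(L)$ which lowers $n$ by $1$. Finite generation follows once the Koszul complex of finitely many $e_x$ is exact for large $n$. We prove this by a recursion from $L$ to $L-C$, for a smooth curve $C$. Elementary transformations along $C$ form a correspondence between two moduli stacks. The Koszul complex of enough points of $C$ maps to a complex which is acyclic along one projection, and the other projection expresses the error through $\mu(L-C)$. Elementary transformations do not preserve stability, but for large $n$ the unstable sheaves which occur do not affect the cohomology.

Several ingredients come from elsewhere. A module structure as in Theorem~\ref{fingen} is what Le Potier's strange duality predicts for $H^0$; see \cite[\S3]{G1}. For the correspondences at points and their description as projectivizations see \cite{Ne}, \cite{MMSV}. Elementary transformations along a curve, parametrized by Quot schemes, were used by O'Grady \cite{OG} to study these moduli spaces. Unstable sheaves are removed by Teleman's quantization theorem \cite{T}, in the derived form due to Halpern-Leistner. Ballard \cite{Ba} applied such methods to wallcrossing on rational surfaces.

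\section{Background material}

\begin{Notation}\label{nota}
\begin{enumerate}
\item We write $\<\ ,\ \>$ for the intersection form and $K=K_X$. Polarizations are rational ample classes.
\item If $X=\P^2$, let $F$ be the class of a line. Otherwise fix a morphism from $X$ onto a curve with general fibre $\P^1$, and let $F$ be the numerical class of a fibre. Then $F$ is nef and $\<K,F\><0$. There are infinitely many smooth connected curves $C$ with $\<C,F\>=1$, namely lines, respectively sections.
\item Pullbacks, pushforwards, duals, tensor products and fibre products are derived. For a family $\E$ on $X\times T$ we write $\E_x$ for its restriction to $\{x\}\times T$, and $R\Gamma(X,-)$ and $\RHom$ are taken relative to $T$. The same applies on curves. We write $\fib$ for the cone shifted by $[-1]$.
\end{enumerate}
\end{Notation}

\subsection{Moduli stacks}\label{stacks}
Let $\M=\M(c_1)$ be the derived stack of torsion-free sheaves $E$ of rank $r$ with an isomorphism $\det E\cong c_1$, and let $\E$ be the universal sheaf. The tangent complex is $\RHom(\E,\E)_0[1]$, so $\M$ is quasi-smooth. The derived structure lets us use base change without checking flatness.

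For $b\ge0$ let $\M^b_n\subset\M$ be the open substack where $c_2=n$ and the maximal $\omega$-slope of a subsheaf exceeds the slope of $E$ by at most $b$. It is of finite type \cite[Thm.~3.3.7]{HL}. Let $\M^{ss}_n\subset\M^0_n$ be the Gieseker semistable locus. We add an index $\omega$ when the polarization varies. The classical truncation of $\M_n^{ss}$ has the projective good moduli space $M_\omega(n)$, so perfect complexes on $\M_n^{ss}$ have finite-dimensional total cohomology.

If $\<\omega,K\><0$, then $\M^{ss}_n$ is smooth. For any $\omega$ its truncation has the expected dimension when $n\gg0$ \cite[\S9.3]{HL}. In both cases $\M^{ss}_n$ is a classical stack.

\subsection{Determinant line bundles}\label{det}
For $v\in K(X)$ put $\lambda(v):=\det R\Gamma(X,\E\otimes v)^{-1}\in\Pic(\M)$. Since the determinant is fixed, $\lambda([\oo_x])$ is trivial. So for $v$ of rank $0$ the bundle $\lambda(v)$ depends only on $\det v$. For every line bundle $L$ we put $\mu(L):=\lambda(1-[L^{-1}])$. This is additive in $L$. If $N$ is a line bundle on a smooth curve $C\subset X$, Serre duality gives
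\begin{equation}\label{detW}
\det\RHom(\E,N)\cong\mu(-C).
\end{equation}

On $M_\omega(n)$ we denote by $\mu(L)$ the direct image from the classical stack of semistable sheaves. It has the same cohomology as $\mu(L)$ on that stack. It is the usual determinant line bundle of \cite[\S8.1]{HL}, \cite[\S2]{G1} whenever that is defined, in particular if $r$ divides $\<c_1,L\>$ and $\omega$ lies on no wall. On $\M$ we make no divisibility assumption.

\begin{Definition}
A complex on $\M$ is {\it tautological of type} $(L,k)$ if it is a direct summand of a shift of $\mu(L)\otimes\mathcal A_1\otimes\dots\otimes\mathcal A_k$, where each $\mathcal A_j$ is $R\Gamma(X,\E\otimes A_j)$ or $\RHom(\E,A_j)$ for a coherent sheaf $A_j$ on $X$.

A complex $\F$ on $\M$ is {\it negligible} if for every $b$ we have $R\Gamma(\M_n^b,\F)=0$ for all sufficiently large $n$.
\end{Definition}

\subsection{Walls}\label{walls}
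Put $\nu(E):=c_1(E)/\rk E\in\Num(X)_\R$ and $\Delta(E):=\frac12\nu(E)^2-\mathrm{ch}_2(E)/\rk E$. On $\M^b_n$ we have $\Delta=n/r+\text{const}$. Let $E$ have a filtration with torsion-free factors $E_i$, with invariants $r_i,\nu_i,\Delta_i$, and put $\xi_{ij}:=\nu_i-\nu_j$. Then
\begin{align}
r\Delta(E)&=\sum_ir_i\Delta_i-\frac1{2r}\sum_{i<j}r_ir_j\xi_{ij}^2,\label{disc}\\
-\chi(E_i,E_j)&=r_ir_j\Big(\Delta_i+\Delta_j-\tfrac12\<\xi_{ij},\xi_{ij}+K\>-\chi(\oo_X)\Big).\label{RR}
\end{align}

For fixed $n$, the {\it walls} are the hyperplanes $\xi^\perp$ with $\xi\in\frac1{r!}\Num(X)$ and $0<-\xi^2\le4r\Delta$. They are locally finite in the ample cone. We use the following standard consequence of \eqref{disc} and the Bogomolov inequality (see \cite[\S4.C]{HL}, \cite{MW}, \cite{Y}). Assume that every wall which meets the half-open segment $(\omega,\omega']$ contains it. Then every $\omega'$-semistable sheaf is slope semistable for $\omega$. Moreover the $\omega'$-Harder--Narasimhan factors of a sheaf which is slope semistable for $\omega$ all have the same $\omega$-slope.

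\subsection{Projectivizations}
Let $W$ be a perfect complex of Tor-amplitude $[0,1]$ and rank $w\in\Z$ on a derived stack $T$. Let $p:\P(W)\to T$ parametrize line bundles $\oo(-1)$ with a map to $W$ which is nonzero at every point. If $W=[W_0\to W_1]$, this is the derived zero locus of a section of $W_1(1)$ on the bundle of lines in $W_0$. Pushing forward the Koszul complex gives exact triangles \cite[Thm.~5.6]{J}
\begin{equation}\label{serre}
\Sym^j(W^\vee)\to p_*\oo(j)\to\det W\otimes\Sym^{-j-w}(W)[1-w],
\end{equation}
where negative symmetric powers are zero. In particular
\begin{equation}\label{EN}
\fib(\oo\to p_*\oo)=\begin{cases}0,&w\ge1,\\ \det W\otimes\Sym^{-w}(W)[-w],&w\le0.\end{cases}
\end{equation}
Note that $\Sym^m(W)$ is a direct summand of $W^{\otimes m}$.

\section{Wallcrossing for large second Chern class}

\subsection{Vanishing of the wallcrossing}
We use the quantization theorem in the following form.

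\begin{Theorem}[{\cite[Prop.~2.1.3]{H2}; see also \cite[\S\S2, 5]{H1}, \cite{H3}}]\label{quant}
Let $\U$ be a quasi-smooth derived stack of finite type over $\C$ with affine diagonal. Let $\iota:\mathcal S\to\U$ be a $\Theta$-stratum with normal complex $\mathcal N=\mathbb L_{\mathcal S/\U}^\vee[1]$. Choose the sign of the weights on its centre so that those of $\mathcal N$ are negative. If $\F$ is perfect and all weights of $\iota^*\F\otimes\det\mathcal N$ are negative, then $R\Gamma(\U,\F)\to R\Gamma(\U\setminus\mathcal S,\F)$ is an isomorphism.
\end{Theorem}

In the references the hypothesis is put on $\iota^!\F$. This is a shift of $\iota^*\F\otimes\det\mathcal N$, because $\mathcal S$ is also quasi-smooth, so that both dualizing complexes are shifted determinants of the cotangent complexes.

\begin{Lemma}\label{strata}
Fix $L,k,b$ and a compact set $\Omega$ of ample classes. There is an $n_0$ with the following property. Let $n\ge n_0$, $\omega\in\Omega$ and $\U=\M^b_{n,\omega}$. Let $\omega'$ be a polarization such that $\U$ contains, with each sheaf, the direct sum of its $\omega'$-Harder--Narasimhan factors. Then
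$$R\Gamma(\U,\F)\cong R\Gamma(\U\cap\M^{ss}_{n,\omega'},\F)$$
by restriction, for every $\F$ which is tautological of type $(L,k)$.
\end{Lemma}

\begin{proof}
We remove the finitely many unstable Harder--Narasimhan strata \cite{Ni} of $\U$ one at a time, always taking one of maximal type. Consider a stratum with factors $E_1,\dots,E_l$, where $l\ge2$ and $E_1\subset E$. Give $E_i$ the weight $a_i:=\sum_jjr_j-ri$. These weights decrease, $|a_i|\le r^2$, and $\sum r_ia_i=0$, as the fixed determinant requires. They make the stratum a $\Theta$-stratum in the remaining open substack. At $\bigoplus E_i$ its normal complex is $\bigoplus_{i<j}\RHom(E_i,E_j)[1]$. So $\det\mathcal N$ has weight $-\eta$, where
$$\eta=-\sum_{i<j}r(j-i)\,\chi(E_i,E_j).$$

Fix a norm on $\Num(X)_\R$ and put $\Sigma:=\sum_i\Delta_i+\sum_{i<j}\|\xi_{ij}\|^2$. All constants below depend only on $X,r,c_1,L,k,b,\Omega$. We have $\Delta_i\ge0$ by the Bogomolov inequality. Since $\bigoplus E_i\in\U$, we have $|\<\xi_{ij},\omega\>|\le rb$. The Hodge index theorem then gives $-\xi_{ij}^2\ge\epsilon\|\xi_{ij}\|^2-O(1)$ with $\epsilon>0$. By \eqref{RR} we get $\eta\ge\epsilon'\Sigma-O(1)$ with $\epsilon'>0$.

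The weight of $\mu(L)$ is $-\sum_ia_ir_i\<\nu_i-\nu(E),L\>=O(\sqrt\Sigma)$. The weights of each $\mathcal A_j$ are among the $\pm a_i$. So all weights of $\F$ are smaller than $\eta$ once $\Sigma$ is large. By \eqref{disc} we have $\Delta(E)=O(\Sigma)$, so this holds for all strata once $n$ is large. Now apply Theorem~\ref{quant}.
\end{proof}

\begin{Proposition}\label{indep}
\begin{enumerate}
\item Given $\omega,L,k,b$, there is an $n_0$ such that $R\Gamma(\M^b_n,\F)\to R\Gamma(\M_n^{ss},\F)$ is an isomorphism for all $n\ge n_0$ and all $\F$ tautological of type $(L,k)$.
\item Given $L$ and a compact convex set $\Omega$ of ample classes, there is an $n_0$ such that for $n\ge n_0$ the groups $H^i(\M^{ss}_{n,\omega},\mu(L))$ do not depend on the polarization $\omega\in\Omega$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Part (1) is Lemma~\ref{strata} with $\omega'=\omega$. For (2), fix $n$ and join two polarizations by a segment. Subdivide it at its transversal intersections with walls, and at one further rational point of each resulting interval. This reduces us to a pair $\omega,\omega'$ as in \S\ref{walls}. Then Lemma~\ref{strata} with $b=0$ identifies the cohomology of both $\M^{ss}_{n,\omega}$ and $\M^{ss}_{n,\omega'}$ with that of $\M^0_{n,\omega}$.
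\end{proof}

Together with \S\ref{stacks} this proves Theorem~\ref{main}(2).

\subsection{Serre duality}
Let $d_n:=2rn-(r-1)c_1^2-(r^2-1)\chi(\oo_X)$ be the expected dimension.

\begin{Proposition}\label{dual}
If $r$ divides $\<c_1,L\>$, then for $n\gg0$ and all $i$
$$h^i(M_\omega(n),\mu(L))=h^{d_n-i}(M_\omega(n),\mu(rK-L)).$$
\end{Proposition}

\begin{proof}
For $m\gg0$ the class $\omega+mF$ is ample and negative on $K$. By Proposition~\ref{indep}(2) we may replace $\omega$, for each large $n$, by a polarization near this class which lies on no wall. Then $\mu(L)$ and $\mu(rK)$ are line bundles on $M:=M_\omega(n)$. As a good quotient of a smooth scheme, $M$ is normal and Cohen--Macaulay.

The Jordan--H\"older factors of a semistable sheaf now all have the same $\nu$ and $\Delta$, and there is no $\Ext^2$ between them. By \eqref{RR} the strictly semistable locus has codimension at least $2\Delta-\chi(\oo_X)>0$ in $\M_n^{ss}$. So $M$ has pure dimension $d_n=2r^2\Delta+O(1)$. Polystable sheaves with at least two stable summands, of ranks $r_i$, depend on at most $2\Delta\sum r_i^2+O(1)$ parameters. Thus for large $n$ they have codimension at least $2$ in $M$. By Serre duality on $M$ it remains to show that the canonical bundle $\det\RHom(\E,\E)$ of the stable locus is $\mu(rK)$.

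This is well known up to torsion \cite[\S8.3]{HL}, but we need it exactly. The stable stack has the same Picard group as a smooth quasiprojective scheme $T$, which is open with complement of codimension at least $2$ in a vector bundle over it. Work on a component of $T$, and let $E_0$ be one member of the family. The class $\alpha=[\E]-[E_0]$ has rank $0$ and trivial determinant. So $\alpha$ and $\alpha^\vee$ lie in the second step of the codimension filtration of $K(X\times T)$. Then $\alpha^\vee\alpha$ lies in the fourth step, and its pushforward to $T$ has trivial determinant. Expanding $\alpha^\vee\alpha$ and using Serre duality on $X$ we get
$$\det\RHom(\E,\E)\cong\lambda\big([E_0^\vee](1-[K])\big)^{-1}\cong\mu(rK).\qedhere$$
\end{proof}

\section{Modifications at points}\label{points}

Let $\ZZ$ be the derived stack of exact sequences
$$0\to E\to E^+\to\ell\otimes\oo_x\to0$$
with $E^+\in\M$, $x\in X$ and $\ell$ a line. Let $u:\ZZ\to\M$ record $E$, and let $v:\ZZ\to\M\times X$ record $(E^+,x)$. We have $E\in\M^b_n$ if and only if $E^+\in\M^b_{n-1}$. The map $v$ is the projectivization of $\E^\vee$, which has Tor-amplitude $[0,1]$ and rank $r$. So $v_*\oo=\oo$ by \eqref{EN}. The sequence gives $u^*\mu(L)\cong v^*(\mu(L)\boxtimes L)$. Pullback by $u$, followed by a K\"unneth projection, therefore defines
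\begin{equation}\label{e}
e:H^i(\M^b_n,\mu(L))\to H^i(\M^b_{n-1},\mu(L))\otimes H^0(X,L).
\end{equation}

Let $\ZZ_x$ be the fibre over $x$, with its two maps $u,v$ to $\M$. A nonsplit extension of $\oo_x$ by a torsion-free sheaf is torsion-free. So $u:\ZZ_x\to\M$ is the projectivization of $\RHom(\oo_x,\E)[1]\cong\E_x[-1]$. By \eqref{EN},
$$\I_x:=\fib(\oo_\M\to u_*\oo_{\ZZ_x})$$
is a direct summand of $\E_x^{\otimes r}$, and hence tautological. For a finite set $S\subset X$ put $\I_S:=\bigotimes_{x\in S}\I_x$. Let $\ZZ_S$ be the fibre product of the maps $u:\ZZ_x\to\M$ for $x\in S$. It parametrizes $E\subset E^+$ with $E^+/E\cong\oo_S$. Its map $v$ recording $E^+$ is the fibre product of the $\P(\E_x^\vee)$, so again $v_*\oo=\oo$.

We say that a complex $\F$ {\it ignores} $S$ if it is constructed functorially from the restriction of $\E$ to $X\setminus S$. Then $u^*\F=v^*\F$ on $\ZZ_S$. Examples are $\I_y$ for $y\notin S$, and $\RHom(\E,A)$ if the support of $A$ misses $S$. Another is $\mu(L)$, once we choose a rational section of $L$ which is regular and nonzero on $S$. If $\F$ ignores $x$, we get an exact triangle
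\begin{equation}\label{triangle}
R\Gamma(\M^b_n,\F\otimes\I_x)\to R\Gamma(\M^b_n,\F)\xrightarrow{\ e_x\ }R\Gamma(\M^b_{n-1},\F),
\end{equation}
where $e_x=(v^*)^{-1}u^*$.

If $\F$ ignores $\{x,y\}$ with $x\ne y$, then $e_xe_y=e_ye_x$ on cohomology, because both are the operator $(v^*)^{-1}u^*$ of $\ZZ_{\{x,y\}}$. Also $e_y$ commutes with the first map of \eqref{triangle}. For $\F=\mu(L)$, the operator $e_x$ is \eqref{e} followed by evaluation at $x$. Evaluations span $H^0(X,L)^\vee$, so \eqref{e} defines an action of $\Sym H^0(X,L)^\vee$. By Proposition~\ref{indep}(1), its transpose gives the module structure on $D(L)$.

\begin{Lemma}\label{koszul}
\begin{enumerate}
\item If $\F$ is negligible and ignores $x$, then $\F\otimes\I_x$ is negligible.
\item If $\mu(L)\otimes\I_S$ is negligible for some finite $S$, then $D(L)$ is finitely generated.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (1) follows from \eqref{triangle}. For (2) let $S=\{x_1,\dots,x_m\}$ and
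$$D_k:=\bigoplus_{n\ge n_0}H^*(\M^0_n,\mu(L)\otimes\I_{\{x_1,\dots,x_k\}})^\vee .$$
By Proposition~\ref{indep}(1) we can choose $n_0$ so that all summands are finite-dimensional and $D_0=D(L)$. We show by descending induction that $D_k$ is finitely generated over $B_k:=\C[e_{x_{k+1}},\dots,e_{x_m}]$. By assumption $D_m$ is finite-dimensional.

By \eqref{triangle} the $B_k$-linear map $D_{k-1}/e_{x_k}D_{k-1}\to D_k$ is injective in degrees $n>n_0$. So its source is finitely generated over $B_k$ if $D_k$ is. By the graded Nakayama lemma, $D_{k-1}$ is then finitely generated over $B_{k-1}$. Finally, $B_0$ acts on $D(L)$ through $\Sym H^0(X,L)^\vee$.
\end{proof}

\section{Modifications along a curve}

\subsection{Quotients and subsheaves of rank one}
Let $C$ be a smooth connected projective curve, and let $N$ be a line bundle on $C$. The stack $\cc_{k,d}$ of coherent sheaves of rank $k\ge1$ and degree $d$ on $C$ is smooth and irreducible. The sheaves with torsion of length $m$ have codimension $km$ in it. The same holds for the fibre $\cc_{1,N}$ over $N$ of the determinant map from $\cc_{1,\deg N}$ to the Picard scheme. The universal sheaf $Q$ on $C\times\cc_{1,N}$ defines a line bundle $\zeta$ by
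$$\det Q=N\boxtimes\zeta^{-1}.$$

We consider the projective morphisms
$$\pi:\Quot_N\to\cc_{r,d},\qquad\pi':\Sub_N\to\cc_{r,d'},$$
which parametrize quotients $V\twoheadrightarrow Q$, respectively subsheaves $Q\subset V'$, with $Q\in\cc_{1,N}$. Both total spaces are smooth and irreducible, being vector bundle stacks of extensions over $\cc_{1,N}\times\cc_{r-1,*}$. We put
$$w:=\chi(V,N),\qquad w':=\chi(N,V').$$
The next two lemmas can be checked on smooth charts of the base, where the usual results on varieties apply.

\begin{Lemma}\label{quot}
Let $W:=\RHom(V,N)$ and $p:\P(W)\to\cc_{r,d}$. There is a morphism $\phi:\Quot_N\to\P(W)$ over $\cc_{r,d}$ with $\phi^*\oo(-1)=\zeta$ and $\phi_*\oo=\oo$.
\end{Lemma}

\begin{proof}
A family of rank one sheaves has a canonical map $Q\to\det Q$. For a locally free resolution $A_1\to A_0$ it is induced by $A_0\otimes\det A_1\to\det A_0$. On a single sheaf its kernel is the torsion, and its image is $(\det Q)(-D)$, where $D$ is the divisor of the torsion. Composition with $V\to Q$ defines a proper morphism $\phi$ with $\phi^*\oo(-1)=\zeta$.

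This is an isomorphism over the nonempty open substack of surjective maps $V\to N$. It is also surjective. Indeed, let $V\to N$ have image $N(-D)$. Its kernel has rank $r-1\ge1$, so it contains a subsheaf $V_0$ with quotient $\oo_D$, and we take $Q=V/V_0$. Therefore $\P(W)$ is irreducible of the expected dimension. So it is classical and a local complete intersection, and $\phi$ is a resolution of singularities.

At a map with image $N(-D)$, the obstruction space of $\P(W)$ is the cokernel of $\Ext^1(V,V)\to\Ext^1(V,N)$, which is $\Ext^1(V,N|_D)$. It vanishes if $D=0$ or if $V$ is locally free. So over the singular locus of $\P(W)$ both $Q$ and $V$ have torsion.

This condition has codimension at least $2$ in $\Quot_N$. To see this, note that outside codimension $2$ a quotient with torsion has the form $Q=N(-x)\oplus\oo_x$, with locally free kernel $V_0$. The general extension of such a $Q$ by $V_0$ is locally free, since $\Ext^1(\oo_x,V_0)\ne0$.

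Hence $\P(W)$ is normal and Gorenstein, and every exceptional divisor of $\phi$ lies generically over its smooth locus. All discrepancies of $\phi$ are therefore nonnegative. So the singularities are canonical, hence rational, and $\phi_*\oo=\oo$.
\end{proof}

\begin{Lemma}\label{sub}
Let $y_1,\dots,y_k,z_1,\dots,z_l$ be points of $C$, not necessarily distinct. If $l<j<w'-k$, then
$$\pi'_*\big(\zeta^{-j}\otimes Q_{y_1}\otimes\dots\otimes Q_{y_k}\otimes Q_{z_1}^\vee\otimes\dots\otimes Q_{z_l}^\vee\big)=0 .$$
\end{Lemma}

\begin{proof}
We use induction on $k+l$, for all $N$ and $d'$ at once.

Let $k=l=0$. The fibre of $\pi'$ over a vector bundle $V'$ is the projective space $\P(\Hom(N,V'))$. It has dimension at least $w'-1$, and $\zeta$ restricts to $\oo(1)$. In particular $\pi'$ is surjective and $\zeta$ is relatively big. For $y\in C$ and all $m\gg0$ the bundle $\det R\Gamma(C,(V'/Q)(my))$ is relatively ample. Up to a pullback from the base it equals $\det R\Gamma(C,V'/Q)\otimes\zeta^m$. So $\zeta$ is relatively nef.

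By relative Kawamata--Viehweg vanishing \cite[Thm.~1-2-3]{KMM}, the bundle $K_{\pi'}\otimes\zeta^j$ has no higher direct images for $j>0$. Its direct image is torsion-free, and is generically zero for $j<w'$. So $\pi'_*(K_{\pi'}\otimes\zeta^j)=0$, and Grothendieck duality gives $\pi'_*\zeta^{-j}=0$.

For the induction step let $y\in C$. Let $q:\mathcal P\to\Sub_N$ be the projectivization of $\RHom(\oo_y,Q)\cong Q_y[-1]$, a complex of rank $-1$ and determinant $\zeta$. Put $\ell=\oo_{\mathcal P}(-1)$. Then \eqref{serre}, applied to $\oo$ and $\oo(1)$, gives exact triangles
\begin{equation}\label{two}
Q_y\to\zeta^{-1}\to q_*q^*\zeta^{-1},\qquad q_*\ell^{-1}[-2]\to\zeta\to Q_y^\vee .
\end{equation}

The stack $\mathcal P$ parametrizes chains $\ell\otimes\oo_y\subset Q\subset V'$. Let $\mathcal P_0$ parametrize only $\ell\otimes\oo_y\subset V'$. Dividing by this subsheaf exhibits $\mathcal P\to\mathcal P_0$ as a base change of $\Sub_{N(-y)}\to\cc_{r,d'-1}$, with universal subsheaf $\overline Q=Q/(\ell\otimes\oo_y)$. Here $\zeta$ is unchanged and $w'$ becomes $w'+r-1$. The bundle $\ell$ comes from $\mathcal P_0$, and each $q^*Q_z$ is an extension of $\overline Q_z$ by a complex from $\mathcal P_0$.

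Now replace one factor by means of \eqref{two}. For a factor $Q_y$, all resulting terms, on $\Sub_N$ or on $\mathcal P$, have parameters $(j+1,k',l')$ with $k'<k$ and $l'\le l$. For a factor $Q_y^\vee$, they have parameters $(j-1,k',l')$ or $(j,k',l')$ with $k'\le k$ and $l'<l$. The inequalities hold in every case, so all terms push forward to zero by induction.
\end{proof}

\subsection{The correspondence}\label{corr}
Now let $i:C\to X$ be a smooth connected curve on $X$, and put $\M':=\M(c_1-C)$. Let $\HH_N$ be the derived stack of exact sequences
\begin{equation}\label{hecke}
0\to E'\to E\to i_*Q\to0,\qquad E\in\M,\quad Q\in\cc_{1,N}.
\end{equation}
Since $\det i_*Q=\oo(C)$ canonically, we have $E'\in\M'$.

By adjunction, over any derived base, such a sequence is the same as a fibrewise surjective map $E|_C\to Q$. It is also the same as a fibrewise injective map $Q\to i^!E'[1]=E'(C)|_C$; here $E$ is the preimage of $Q$ in $E'(C)$. So the two projections
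$$\M\xleftarrow{\ \pi\ }\HH_N\xrightarrow{\ \pi'\ }\M'$$
are the base changes of $\Quot_N$ along $E\mapsto V=E|_C$, and of $\Sub_N$ along $E'\mapsto V'=E'(C)|_C$.

We have $d=\<c_1,C\>$ and $d'=d+(r-1)C^2$. Riemann--Roch and \eqref{hecke} give
\begin{equation}\label{numbers}
w+w'=-C^2-r\<K,C\>,\qquad\pi^*\mu(L)\cong\pi'^*\mu(L)\otimes\zeta^{\<L,C\>}.
\end{equation}
Raising $\deg N$ by $1$ raises $w$ by $r$.

\begin{Lemma}\label{sandwich}
Let $\F$ be tautological, and let $\G$ be a perfect complex on $\HH_N$ with $\pi'_*\G=0$. If there is a morphism $\F\to\pi_*\G$ with negligible cone, then $\F$ is negligible.
\end{Lemma}

\begin{proof}
Put $c=\<C,\omega\>$. The number $n'=c_2(E')$ is determined by $n=c_2(E)$. From $E'\subset E\subset E'(C)$ we get
$$\pi^{-1}(\M^b_n)\subset\pi'^{-1}(\M'^{\,b+c}_{n'})\subset\pi^{-1}(\M_n^{b+2c}).$$
The complex $\G$ has no cohomology on the middle stack. So the restriction map
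$$R\Gamma(\M^{b+2c}_n,\pi_*\G)\to R\Gamma(\M^b_n,\pi_*\G)$$
is zero. For $n\gg0$ it agrees with the restriction map for $\F$, which is an isomorphism by Proposition~\ref{indep}(1). Hence both sides vanish.
\end{proof}

\section{Recursion and rationality}

\subsection{The start of the recursion}

\begin{Proposition}\label{start}
Let $\<L-rK,F\>=1$, and let $\T=\bigotimes_{j=1}^l\RHom(\E,A_j)$ with $A_j$ coherent sheaves on $X$. Then $\mu(L)\otimes\T$ is negligible.
\end{Proposition}

\begin{proof}
First consider $\F=\mu(L)\otimes\E_{y_1}^\vee\otimes\dots\otimes\E^\vee_{y_l}$ for arbitrary points $y_j\in X$. Let $C\cong\P^1$ be a curve of class $F$ which misses them. Choose $N$ with $1\le w\le r$. By \eqref{numbers}, $w+w'$ equals $2r$ or $3r-1$, so $w'\ge r\ge2$. Put
$$\G:=\pi^*(\F\otimes\mu(C))\otimes\zeta^{w}[w-1].$$
By Lemma~\ref{quot}, \eqref{serre} and \eqref{detW} we have $\pi_*\zeta^w=\mu(-C)[1-w]$. So $\pi_*\G\cong\F$.

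On the other hand $E$ and $E'$ agree near the $y_j$. By \eqref{numbers}, $\G$ is therefore a pullback from $\M'$, tensored with $\zeta$ to the power
$$\<L,C\>+C^2+w=1+r\<K,C\>+C^2+w=1-w'.$$
So $\pi'_*\G=0$ by Lemma~\ref{sub}, and $\F$ is negligible by Lemma~\ref{sandwich}. The cone in that lemma is zero here, so the bound on $n$ comes only from Proposition~\ref{indep}(1). It is thus independent of the points: there is an $n_0$ with $R\Gamma(\M^{ss}_n,\F)=0$ for all $n\ge n_0$ and all $(y_1,\dots,y_l)\in X^l$.

Let $\mathcal K_n$ be the pushforward of $\mu(L)\otimes(\E^\vee\boxtimes\dots\boxtimes\E^\vee)$ from $\M^{ss}_n\times X^l$ to $X^l$. It has bounded coherent cohomology. For $n\ge n_0$ all its derived fibres vanish, so $\mathcal K_n=0$. Hence
$$R\Gamma(\M_n^{ss},\mu(L)\otimes\T)=R\Gamma\big(X^l,\mathcal K_n\otimes(A_1\boxtimes\dots\boxtimes A_l)\big)=0,$$
and we conclude by Proposition~\ref{indep}(1).
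\end{proof}

\subsection{The recursion}

\begin{Proposition}\label{recursion}
Let $\<L-rK,F\>\ge1$, and let $Y\subsetneq X$ be closed. Let $\T=\bigotimes_{j=1}^l\RHom(\E,A_j)$ with $A_j$ coherent sheaves supported in $Y$. Then $\mu(L)\otimes\T\otimes\I_{S}$ is negligible for some finite set $S\subset X\setminus Y$.
\end{Proposition}

\begin{proof}
We use induction on $\<L-rK,F\>$. If it is $1$, take $S=\emptyset$ by Proposition~\ref{start}. Now let it be larger.

{\bf Step 1.} We make the choices, in the following order. Take a smooth connected curve $C\not\subset Y$ with $\<C,F\>=1$. Take a finite set $S_1\subset C\setminus Y$, and then a line bundle $N$ on $C$ of very negative degree, such that
\begin{equation}\label{choice}
l<|S_1|-\<L,C\><w'-(r-1)|S_1| .
\end{equation}
For $I\subset S_1$ put $N_I:=N(\sum_{x\in I}x)$. Let $\pi_I:\HH_{N_I}\to\M$ be the projection, and put $\mathcal B_I:=\fib(\oo\to\pi_{I*}\oo)$. By Lemma~\ref{quot}, \eqref{EN} and \eqref{detW}, $\mathcal B_I$ is a direct summand of a shift of $\mu(-C)\otimes\RHom(\E,i_*N_I)^{\otimes m}$ for some $m\ge0$.

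Apply the induction hypothesis to $L-C$ and $Y\cup C$ for each $I$, and let $S_2\subset X\setminus(Y\cup C)$ be the union of the resulting sets. Put
$$\F:=\mu(L)\otimes\T\otimes\I_{S_2}.$$
By Lemma~\ref{koszul}(1), $\F\otimes\mathcal B_I$ is negligible for every $I\subset S_1$. Note that $\F$ ignores $S_1$. We will show that $\F\otimes\I_{S_1}$ is negligible, so that $S=S_1\cup S_2$ has the required property.

{\bf Step 2.} We construct a complex $\G$ on $\HH_N$ with $\pi'_*\G=0$. For $x\in S_1$ let $\Y_x\to\HH_N$ be the projectivization of $\RHom_C(\oo_x,V'/Q)\cong(V'/Q)_x[-1]$. It parametrizes chains
$$E'\subset E\subset E^+\subset E'(C),\qquad E^+/E\cong\oo_x .$$
Let $\J_x$ be the fibre of the map from $\oo_{\HH_N}$ to the pushforward of $\oo_{\Y_x}$. By \eqref{EN} it is a direct summand of
$$\zeta^{-1}\otimes(\det V'_x)^{-1}\otimes(V'/Q)_x^{\otimes(r-1)}.$$
Put $\G:=\pi^*\F\otimes\bigotimes_{x\in S_1}\J_x$.

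We examine the factors of $\G$. The complex $(V'/Q)_x$ is the cone of $Q_x\to V'_x$, and $V'_x$ comes from $\M'$. The complex $\pi^*\I_{S_2}$ comes from $\M'$, because $S_2$ misses $C$. By \eqref{hecke}, $\RHom(E,A_j)$ is an extension of $\RHom(E',A_j)$ by $\RHom_C(Q,i^!A_j)$. Since $C\cap Y$ is finite, $i^!A_j$ has cohomology of finite length. So $\RHom_C(Q,i^!A_j)$ is an iterated extension of shifts of complexes $Q_z^\vee$.

With \eqref{numbers} we see that $\G$ is a direct summand of an iterated extension of complexes
$$\pi'^*(\,\cdot\,)\otimes\zeta^{\<L,C\>-|S_1|}\otimes Q_{y_1}\otimes\dots\otimes Q_{y_k}\otimes Q^\vee_{z_1}\otimes\dots\otimes Q^\vee_{z_{l'}}$$
with $k\le(r-1)|S_1|$ and $l'\le l$. By \eqref{choice} and Lemma~\ref{sub} we get $\pi'_*\G=0$.

{\bf Step 3.} We compare $\pi_*\G$ with $\F\otimes\I_{S_1}$. Forgetting $E'$ gives maps $\Y_x\to\ZZ_x$ over $\pi$. They induce maps $\pi^*\I_x\to\J_x$, and so a morphism
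$$\gamma:\F\otimes\I_{S_1}\to\pi_*\G .$$
For $I\subset S_1$ let $\Y_I$ be the fibre product of the $\Y_x$, $x\in I$, over $\HH_N$. From now on we restrict all stacks to the locus $E\in\M^b_n$. By the K\"unneth formula, $R\Gamma(\M^b_n,\gamma)$ is the map of total fibres induced by the map of cubes
$$\gamma_I:R\Gamma(\ZZ_I,\F)\to R\Gamma(\Y_I,\F),\qquad I\subset S_1 .$$
Here $\F$ is evaluated on $E$, or equivalently on $E^+$, since it ignores $S_1$.

Forgetting $E$ gives the horizontal maps of a commutative square
$$\begin{array}{ccc}
\Y_I&\longrightarrow&\pi_I^{-1}(\M^b_{n-|I|})\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
\ZZ_I&\longrightarrow&\M^b_{n-|I|}.
\end{array}$$
Both of them push $\oo$ forward to $\oo$. For the lower one this was noted in \S\ref{points}. The upper one is the fibre product of the $\P((Q^+_x)^\vee)$ for $x\in I$, where $Q^+=E^+/E'$ has rank $1$ on $C$, so \eqref{EN} applies.

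Therefore $\fib(\gamma_I)=R\Gamma(\M^b_{n-|I|},\F\otimes\mathcal B_I)$, which vanishes for $n\gg0$ by Step~1. So the cone of $\gamma$ is negligible, and Lemma~\ref{sandwich} finishes the proof.
\end{proof}

\subsection{Rationality of the generating function}

\begin{proof}[Proof of Theorem~\ref{main}(1), Theorem~\ref{fingen} and Corollary~\ref{cor}]
By the Bogomolov inequality $M_\omega(n)$ is empty for $n\ll0$. So the terms with $n<n_0$ contribute an element of $\Z[s,t^{\pm1}]$ to $Z^\omega(L;s,t)$.

Assume first $\<L-rK,F\>\ge1$. Then $H^0(X,rK-L)=0$, since $F$ is nef. By Proposition~\ref{recursion} with $\T=\oo$ and Lemma~\ref{koszul}(2), the module $D(L)$ is finitely generated. So only finitely many $i$ occur in it. For each of them the Hilbert series is an integral Laurent polynomial divided by $(1-t)^{h^0(X,L)}$.

Now assume $\<L-rK,F\>\le0$. Then $\<L,F\><0$, so $H^0(X,L)=0$, and the first case applies to $rK-L$. By Proposition~\ref{dual}, the series $Z^\omega(L;s,t)$ differs in finitely many terms from
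$$s^{d_0}\,Z^\omega(rK-L;s^{-1},s^{2r}t).$$
This gives the denominator $(1-s^{2r}t)^{h^0(X,rK-L)}$. If also $H^0(X,rK-L)=0$, then $D(L)$ is finite-dimensional, which completes the proof of Theorem~\ref{fingen}. Corollary~\ref{cor} follows directly from that theorem.
\end{proof}

\section{The leading term}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
By part (2) we may assume $\<\omega,K\><0$. The number $P(0,1)$ is the rank of the summand of $D(L)$ with $i=0$. This is the dimension of its fibre at a general $f\in H^0(X,L)$. The zero locus $C$ of $f$ is smooth and connected. The dual of the fibre is the space $U$ of sequences $\sigma=(\sigma_n)$ of sections of $\mu(L)$ with
$$e(\sigma_{n+1})=\sigma_n\otimes f .$$

By Proposition~\ref{indep}(1), such a sequence extends uniquely to $\M^b_n$ for $n$ large with respect to $b$. Applying powers of $e_x$, for some $x\notin C$, extends it to all $b$ and $n$, and the relation is preserved. We have $\mu(L)=\rho^*\theta$, where $\rho(E)=E|_C$ and $\theta_V=\det R\Gamma(C,V)^{-1}$. So $\sigma$ has a value $\sigma(E)\in\theta_{E|_C}$ for each $E\in\M$. If $E^+/E\cong\oo_x$, then
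\begin{equation}\label{eigen}
\sigma(E)=\sigma(E^+)\ \text{ for }x\notin C,\qquad\sigma(E)=0\ \text{ for }x\in C.
\end{equation}

Let $\Bun$ be the stack of rank $r$ bundles on $C$ with determinant $c_1|_C$. Since $r$ divides $\<c_1,L\>$, it is isomorphic to the stack of $SL_r$-bundles. So $h^0(\Bun,\theta)=r^g$, by the Verlinde formula at level one \cite{BNR}, \cite{BL}. Sections of $\theta$ extend over the sheaves with torsion, which have codimension $r\ge2$. Their pullbacks satisfy the first relation in \eqref{eigen} in families, and evaluations at points outside $C$ span $H^0(X,L)^\vee$. We get a map $\rho^*:H^0(\Bun,\theta)\to U$, and we show that it is bijective. Fix a very ample $\oo(1)$ on $X$.

{\bf Step 1.} Let $E_1,E_2\in\M$ be vector bundles with an isomorphism $E_1|_C\cong E_2|_C$ in $\Bun$. We show that $\sigma(E_1)=\sigma(E_2)$ for $\sigma\in U$.

For $a\gg0$, a general pair of maps $\oo(-a)^{r-1}\to E_k$, $k=1,2$, which agree on $C$ gives exact sequences
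$$0\to\oo(-a)^{r-1}\to E_k\to I_{Z_k}\otimes A\to0,\qquad A:=c_1\otimes\oo((r-1)a).$$
Here $Z_k$ is finite, reduced and disjoint from $C$. For $a'\gg0$ choose a section of $A(a')$ whose zero locus $G$ is smooth, connected, transversal to $C$, and contains $Z_1\cup Z_2$. Lift it to sections of $E_1(a')$ and $E_2(a')$. After changing one lift by a section of $\oo(a'-a)^{r-1}$, the two agree on $C$.

So $E':=\oo(-a)^{r-1}\oplus\oo(-a')$ has embeddings into $E_1$ and $E_2$ which agree on $C$ and have the same determinant. Their cokernels are line subbundles $N_k\subset V':=E'(G)|_G$ with the same fibres at the points of $C\cap G$. Take a line bundle $N$ on $G$ of very negative degree. Then there are maps $\varphi_k:N\to N_k$ which are equal and nonzero on $C\cap G$, and the evaluation
$$\Hom(N,V')\to\bigoplus_{x\in C\cap G}\Hom(N_x,V'_x)$$
is surjective.

By \S\ref{corr}, applied to $G$, each nonzero $\varphi\in\Hom(N,V')$ gives a sheaf $E_\varphi\in\M$. By \eqref{numbers}, $\sigma(E_\varphi)$ is a homogeneous polynomial in $\varphi$ of degree $|C\cap G|$. By \eqref{eigen} it vanishes whenever $\varphi(x)=0$ for some $x\in C\cap G$. So each of its monomials contains a coordinate of every $\varphi(x)$. By degree it contains no other variable.

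Hence this polynomial is constant on the affine line through $\varphi_1$ and $\varphi_2$. The bundle $E_\varphi|_C$ is also constant on this line, and two trivializations of a line bundle on $\mathbb A^1$ differ by a constant. So $\sigma(E_{\varphi_1})=\sigma(E_{\varphi_2})$. Finally $E_k/E_{\varphi_k}$ has finite length and is supported outside $C$, so $\sigma(E_{\varphi_k})=\sigma(E_k)$ by \eqref{eigen}.

Passing to double duals and using \eqref{eigen}, we get the same statement for sheaves which are only locally free along $C$.

{\bf Step 2.} Let $\M^\circ\subset\M$ be the open substack where $E$ is locally free along $C$ and $\Ext^2(E,E(-C))_0=0$. Then $\rho:\M^\circ\to\Bun$ is smooth. We show that it is surjective.

For $a\gg0$, a given $V\in\Bun$ is an extension of $A|_C$ by $\oo_C(-a)^{r-1}$. For a large general finite set $Z\subset X\setminus C$, Serre duality gives $\Ext^2(I_Z\otimes A,\oo(-a)\otimes\oo(-C))=0$. So the extension lifts to an extension $E$ of $I_Z\otimes A$ by $\oo(-a)^{r-1}$.

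Any $E$ which is locally free along $C$ is moved into $\M^\circ$ by finitely many modifications at points outside $C$. Indeed, $\Ext^2(E,E(-C))_0$ is dual to $\Hom(E,E(K+C))_0$. If this is nonzero, its dimension drops when $E$ is replaced by the kernel of a general map $E\to\oo_x$ with $x$ general, because a nonzero traceless endomorphism does not preserve a general hyperplane.

{\bf Step 3.} By Step~2 the map $\rho^*$ is injective. Let $\sigma\in U$. The stack $\M^\circ\times_{\Bun}\M^\circ$ is smooth, so by Step~1 the two pullbacks of $\sigma$ to it agree. Thus $\sigma|_{\M^\circ}$ descends to some $\tau\in H^0(\Bun,\theta)$.

The element $\sigma-\rho^*\tau$ of $U$ vanishes on $\M^\circ$. By Step~2 and the first relation in \eqref{eigen}, it vanishes at every sheaf which is locally free along $C$. By the second relation it vanishes at all other sheaves. Since $\M^{ss}_n$ is smooth, we get $\sigma=\rho^*\tau$. Hence $P(0,1)=\dim U=r^g$.
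\end{proof}

\begin{Remark}\label{example}
Let $X$ be the Hirzebruch surface $\mathbb F_2$, let $c_1=0$, and let $L$ be the class of the $(-2)$-curve. Theorem~\ref{main}(3) gives $h^0(M_\omega(n),\mu(L))=1$ for $n\gg0$. The pair $(X,L)$ deforms to $(\P^1\times\P^1,\oo(1,-1))$, where $\mu(L)$ has no cohomology for $n\gg0$ by Corollary~\ref{cor}. Since $\<\omega,K\><0$, the relative semistable stack is smooth over the base of the deformation, so the Euler characteristic is constant. Thus on $\mathbb F_2$, for all large $n$, the $K$-theoretic Donaldson invariant is zero, while $\mu(L)$ has both a section and nonzero odd cohomology.
\end{Remark}

\begin{thebibliography}{KMMTZ}

\bibitem[Ba]{Ba} M.~Ballard, {\it Wall crossing for derived categories of moduli spaces of sheaves on rational surfaces}, Algebr. Geom. {\bf 4} (2017).

\bibitem[BL]{BL} A.~Beauville, Y.~Laszlo, {\it Conformal blocks and generalized theta functions}, Comm. Math. Phys. {\bf 164} (1994), 385--419.

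\bibitem[BNR]{BNR} A.~Beauville, M.~S.~Narasimhan, S.~Ramanan, {\it Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. {\bf 398} (1989), 169--179.

\bibitem[G1]{G1} L.~G\"ottsche, {\it Verlinde-type formulas for rational surfaces}, J. Eur. Math. Soc. {\bf 22} (2020), 151--212. Numbering as in arXiv:1609.07327.

\bibitem[G2]{G2} L.~G\"ottsche, {\it Blowup formulas for Segre and Verlinde numbers of surfaces and higher rank Donaldson invariants}, arXiv:2109.13144.

\bibitem[GKW]{GKW} L.~G\"ottsche, M.~Kool, R.~A.~Williams, {\it Verlinde formulae on complex surfaces: $K$-theoretic invariants}, arXiv:1903.03869.

\bibitem[GNY]{GNY} L.~G\"ottsche, H.~Nakajima, K.~Yoshioka, {\it $K$-theoretic Donaldson invariants via instanton counting}, Pure Appl. Math. Q. {\bf 5} (2009), 1029--1111.

\bibitem[GY]{GY} L.~G\"ottsche, Y.~Yuan, {\it Generating functions for $K$-theoretic Donaldson invariants and Le Potier's strange duality}, J. Algebraic Geom. {\bf 28} (2019), 43--98.

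\bibitem[H1]{H1} D.~Halpern-Leistner, {\it Remarks on $\Theta$-stratifications and derived categories}, arXiv:1502.03083.

\bibitem[H2]{H2} D.~Halpern-Leistner, {\it Derived $\Theta$-stratifications and the $D$-equivalence conjecture}, arXiv:2010.01127.

\bibitem[H3]{H3} D.~Halpern-Leistner, {\it A categorical perspective on non-abelian localization}, arXiv:2509.24009.

\bibitem[HL]{HL} D.~Huybrechts, M.~Lehn, {\it The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[J]{J} Q.~Jiang, {\it Derived projectivizations of complexes}, arXiv:2202.11636.

\bibitem[KMM]{KMM} Y.~Kawamata, K.~Matsuda, K.~Matsuki, {\it Introduction to the minimal model problem}, Adv. Stud. Pure Math. {\bf 10} (1987), 283--360.

\bibitem[KMMTZ]{KMMTZ} H.~Kim, J.~Manschot, G.~W.~Moore, R.~Tao, X.~Zhang, {\it Path integral derivations of $K$-theoretic Donaldson invariants}, arXiv:2509.23042.

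\bibitem[MW]{MW} K.~Matsuki, R.~Wentworth, {\it Mumford--Thaddeus principle on the moduli space of vector bundles on an algebraic surface}, Internat. J. Math. {\bf 8} (1997), 97--148.

\bibitem[MMSV]{MMSV} A.~Mellit, A.~Minets, O.~Schiffmann, E.~Vasserot, {\it Coherent sheaves on surfaces, COHAs and deformed $W_{1+\infty}$-algebras}, arXiv:2311.13415.

\bibitem[Ne]{Ne} A.~Negu\c t, {\it Hecke correspondences for smooth moduli spaces of sheaves}, arXiv:1804.03645.

\bibitem[Ni]{Ni} N.~Nitsure, {\it Schematic Harder--Narasimhan stratification}, Internat. J. Math. {\bf 22} (2011), 1365--1373.

\bibitem[OG]{OG} K.~O'Grady, {\it Moduli of vector bundles on projective surfaces: some basic results}, Invent. Math. {\bf 123} (1996), 141--207.

\bibitem[T]{T} C.~Teleman, {\it The quantization conjecture revisited}, Ann. of Math. {\bf 152} (2000), 1--43.

\bibitem[Y]{Y} K.~Yoshioka, {\it Chamber structure of polarizations and the moduli of stable sheaves on a ruled surface}, Internat. J. Math. {\bf 7} (1996), 411--431.

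\end{thebibliography}

\end{document}
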